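\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cD}{\mathcal D}
\newcommand{\avg}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}

\title[Recurrence of the $\star$-edge-reinforced random walk]{A Mermin--Wagner
theorem for Yaglom reversible environments and recurrence of the
two-dimensional $\star$-edge-reinforced random walk}
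\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $\star$-edge-reinforced random walk of Bacallado, Sabot and Tarr\`es is a
non-reversible extension of the linearly edge-reinforced random walk. We show
that it is recurrent on every recurrent graph of bounded degree on which it can
turn around in a bounded number of steps, for all divergence-free initial
weights bounded away from zero and infinity. In particular, the reinforced walks
of every order on $\Z^2$, and their non-backtracking versions, are recurrent at
every strength of reinforcement. The proof rests on a Mermin--Wagner theorem for
the mixing measure, which lives on divergence-free flows. It shows that the
environment decays exponentially in the effective resistance. A Ward identity
for the same measure gives a converse: if resistances to infinity are bounded,
as on $\Z^d$ with $d\ge3$, the weakly reinforced walk is transient.
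\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{Introduction}

The linearly edge-reinforced random walk (ERRW) of Coppersmith and Diaconis
\cite{CD} is a mixture of reversible Markov chains. This paper concerns its
non-reversible relatives, which arose in Bayesian statistics as priors for
Markov chains with memory \cite{Bac}.

The basic example is as follows. Fix $k\ge1$ and $a>0$, and give weight $a$ to
every nearest-neighbour path of $k$ steps in $\Z^d$. The \emph{reinforced walk
of order $k$} starts from a given path of $k-1$ steps. It chooses each new step
with probability proportional to the weight of the path formed by this step and
the $k-1$ preceding ones. The weights of this path and of its reversal are then
each increased by one. For $k=1$ this is the ERRW. For $k,d\ge2$ there is also a
\emph{non-backtracking} version, in which only non-backtracking paths are allowed.

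\begin{theorem}\label{thm:lattice}
Consider the reinforced walk of order $k$ on $\Z^d$, or its non-backtracking
version. If $d\le2$, then for every $a>0$ the walk almost surely visits every
vertex infinitely often. If $d\ge3$ and $a\ge a_0(d,k)$, it almost surely visits
every vertex finitely often.
\end{theorem}

These walks are instances of the \emph{$\star$-edge-reinforced random walk}
($\star$-ERRW) of Bacallado, Sabot and Tarr\`es \cite{BST}. Under a divergence
condition on its weights, the $\star$-ERRW is a mixture of Markov chains that are
reversible only up to an involution of the state space, a property known as
Yaglom reversibility. Theorem~\ref{thm:lattice} is a special case of
Theorem~\ref{thm:main} below, which treats the $\star$-ERRW on general graphs.

Two extreme cases of the model have been studied at length. One is the ERRW.
Its recurrence in two dimensions was proved by Merkl and Rolles \cite{MR} on a
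diluted lattice and by Sabot and Zeng \cite{SZ} on $\Z^2$. Poudevigne \cite{Pou}
extended this to all recurrent graphs by a monotonicity theorem. For $d\ge3$ the
ERRW is recurrent at small weights \cite{ST15,ACK} and transient at large ones
\cite{DST}. For the related vertex-reinforced jump process (VRJP) in two
dimensions, see \cite{BHS,Sab21,KP}. The other extreme is the random walk in
Dirichlet environment, which is always transient for $d\ge3$ \cite{Sab11}, and
which is also transient for $d=2$ if it has a drift \cite{Tou}.

Sabot and Tarr\`es \cite{ST1} began a programme whose aim is to understand the
recurrent and transient phases of the models between these extremes. The mixing
measure and a random Schr\"odinger representation are available on finite graphs
\cite{BST,ST1,ST2}. To our knowledge, neither assertion of
Theorem~\ref{thm:lattice} was known for any $k\ge2$.

The difficulty is that the environment is no longer a family of conductances
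but a divergence-free flow. Mermin--Wagner arguments for the ERRW and the VRJP
multiply the environment by a slowly varying function, and this destroys the
divergence condition. We restore it by sending the excess flow at each vertex
along a short path on which the walk turns around. This correction is local and
linear, but it is singular where some transition probabilities are small. We
therefore switch the deformation off on the clusters of an auxiliary percolation.

Several parts of the argument have precedents. We bound fluctuations from below
by an integration by parts and the Cauchy--Schwarz inequality, as in Mermin
\cite{Mer} and, for the VRJP, Bauerschmidt, Helmuth and Swan \cite{BHS}. The
comparison of the mixing measures for two starting points is due to Merkl and
Rolles \cite{MR}, and the log-convexity of the spanning tree polynomial is used
as in \cite{MR,Sab21,KP}. Freezing a deformation on percolation clusters goes back
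to \cite{ISV,Ric}; see also \cite{KP}. Ward identities were used to prove
delocalisation and transience in \cite{DSZ,DST}. Ours is derived in the
Schr\"odinger variables of \cite{ST2}.

\subsection{Model definitions}

\subsubsection{The $\star$-edge-reinforced random walk}

Let $G=(V,E)$ be a directed graph with an involution $i\mapsto i^*$ of $V$ such
that $e^*=(j^*,i^*)$ is an edge whenever $e=(i,j)$ is. We write $\underline e=i$
for the tail of $e$. A function $w$ on $E$ is \emph{symmetric} if $w_e=w_{e^*}$.
Set $w_i=\sum_{\underline e=i}w_e$, and let $\dv w(i)$ be the outflow minus the
inflow at $i$. For symmetric $w$ we have $\dv w(i)=w_i-w_{i^*}$. If $\sigma$ is
a directed path from $i$ to $j$, then $\sigma^*$ is the dual path from $j^*$ to
$i^*$, and $\one_\sigma(e)$ is the number of times $\sigma$ crosses $e$.

Let $w$ be positive and symmetric. The $\star$-ERRW $(X_n)$ with initial weights
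$w$ is defined as follows. Given its past $\sigma=(X_0,\dots,X_n)$, it leaves
$X_n$ along the edge $e$ with probability proportional to
$w_e+\one_\sigma(e)+\one_{\sigma^*}(e)$. Its law when $X_0=o$ is denoted by
$\PP^w_o$.

Throughout the paper we make three assumptions.
\begin{itemize}
\item[(A1)] $G$ is infinite, it is connected when orientations are ignored, and
all in- and out-degrees are at most $\Delta$.
\item[(A2)] There is $\ell\ge1$ such that every $i$ is joined to $i^*$ by a
directed path of length at most $\ell$.
\item[(A3)] $\alpha\colon E\to[a,b]$ is symmetric and $\dv\alpha=0$, where
$0<a\le b<\infty$.
\end{itemize}
For each $v$ fix a shortest directed path $\gamma_v$ from $v^*$ to $v$. Every edge
$e=(i,j)$ lies on the closed path $c_e$ made of $e$, $\gamma_{j^*}$, $e^*$ and
$\gamma_i$. In particular $G$ is strongly connected. Unless we say otherwise,
$c$, $C$ and the constants implicit in $\asymp$ are positive and depend only on
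$\Delta,\ell,a,b$.

Distances, resistances and recurrence of $G$ refer to the undirected network
with one unit resistor for each element of $E$. For finite $U\ni o$, let $R(o,U)$
be the effective resistance between $o$ and $V\setminus U$. Set
$R_\infty=\sup_{o,U}R(o,U)$. The voltage $h\ge0$ of the unit current from $o$ to
$V\setminus U$ satisfies
\begin{equation}\label{e:voltage}
h|_{V\setminus U}=0,\qquad h_o=\sum_{e\in E}(\nabla_eh)^2=R(o,U),\qquad
|\nabla_eh|\le1 .
\end{equation}
The last bound holds because the total current across each level of $h$ is at
most one.

\subsubsection{The mixing measure}

By subdividing edges (Section~\ref{sec:subdiv}) we may and do assume that $G$
has no loops and no edges with $e=e^*$. Let $\Lambda=\Lambda^*$ be a non-empty
finite subset of $V$. The graph $G_\Lambda$ is obtained by contracting
$V\setminus\Lambda$ to one vertex $\delta=\delta^*$, deleting loops, and merging
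parallel edges, whose weights are added. The resulting weights are still called
$\alpha$, and they are still divergence-free. The walks on $G$ and $G_\Lambda$
agree until they leave $\Lambda$.

In $G_\Lambda$, let $V_0$ be the set of vertices with $i=i^*$. Let $V_1$ contain
one vertex from each remaining pair $\{i,i^*\}$, and let $\tilde E$ contain one
edge from each pair $\{e,e^*\}$. Let $\cC$ be the cone of positive, symmetric,
divergence-free functions $x$ on the edges of $G_\Lambda$. It has dimension
$|\tilde E|-|V_1|$. For $x\in\cC$ set
\[
p_e=\frac{x_e}{x_{\underline e}},\qquad p(\sigma)=\prod_ep_e^{\one_\sigma(e)},
\qquad D(x)=\sum_T\prod_{e\in T}x_e ,
\]
where $T$ runs over the spanning trees directed towards $\delta$. Since
$x_i=x_{i^*}$, every path $\sigma$ from $i$ to $j$ satisfies
\begin{equation}\label{e:yaglom}
x_i\,p(\sigma)=x_j\,p(\sigma^*).
\end{equation}

Call a pair $(u,w)$ \emph{admissible} if $w$ is positive and symmetric and
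$\dv w=\one_{u^*}-\one_u$. For such a pair define
\begin{align}
f^w_u(x)&=\frac{x_u^{1/2}\,D(x)^{1/2}\prod_ep_e^{w_e/2}}
{\prod_{e\in\tilde E}x_e\prod_{i\in V_0}x_i^{1/2}},\label{e:density}\\
Z(u,w)&=\frac{\prod_{e\in\tilde E}\Gamma(w_e)}
{\prod_{i\in V_0}2^{(w_i-\one_{i=u})/2}\,\Gamma\bigl(\frac{w_i+1-\one_{i=u}}2\bigr)
\prod_{i\in V_1}\Gamma(\min\{w_i,w_{i^*}\})}.\label{e:Z}
\end{align}
The function $f^w_u$ is homogeneous of degree $-\dim\cC$. Up to a constant
factor, it therefore defines the same measure on the rays of $\cC$ whichever
affine cross-section is used. We use $\{x_\delta=1\}$, with Lebesgue measure.

\begin{theorem}[{\cite[Theorem 1]{BST}}]\label{thm:BST}
For admissible $(u,w)$, the integral of $f_u^w$ over the cross-section is
$Z(u,w)$ times a constant depending only on $G_\Lambda$. Let $\mu_u^w$ be the
normalised measure. Then the $\star$-ERRW on $G_\Lambda$ with initial weights $w$,
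started at $u$, follows a given path $\sigma$ from $u$ with probability
$\int p(\sigma)\,d\mu^w_u$.
\end{theorem}

Call $v$ \emph{interior} if $\dist(v,V\setminus\Lambda)>6\ell$. For $v$ interior,
or $v=\delta$ with $\gamma_\delta$ the trivial path, set
\[
\theta^v=\tfrac12(\one_{\gamma_v}+\one_{\gamma_v^*}),\qquad
\alpha^v=\alpha+\theta^v,\qquad y_v=x_v\,p(\gamma_v).
\]
Then $\dv\theta^v=\one_{v^*}-\one_v$, so $(v,\alpha^v)$ is admissible. We write
$\mu_v=\mu_v^{\alpha^v}$ and $Z_v=Z(v,\alpha^v)$, and $\E_v$ is the expectation
under $\mu_v$. By \eqref{e:yaglom} we have $p(\gamma_v)=p(\gamma_v^*)$, and hence
\begin{equation}\label{e:RN}
\frac{d\mu_u}{d\mu_v}=\frac{Z_v}{Z_u}\Bigl(\frac{y_u}{y_v}\Bigr)^{1/2}.
\end{equation}
As $\Lambda\uparrow V$, the laws of $x/x_o$ under $\mu_o$ have subsequential
limits $\mu_o^\infty$. Each of them represents $\PP_o^{\alpha^o}$ as a mixture of
irreducible Markov chains on $G$ (Section~\ref{sec:infinite}).

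\subsection{Results}

\subsubsection{Recurrence and transience}

\begin{theorem}\label{thm:main}
Assume {\rm(A1)--(A3)}. Let $o\in V$, and let $w$ be positive symmetric weights
that agree with $\alpha$ outside a finite set.
\begin{enumerate}
\item[(i)] If $G$ is recurrent, then $\PP_o^w$-almost surely every vertex is
visited infinitely often.
\item[(ii)] There is $C_0=C_0(\Delta)$ such that if $R_\infty<\infty$ and
$a\ge C_0(1+R_\infty)$, then $\PP^w_o$-almost surely every vertex is visited
finitely often.
\end{enumerate}
\end{theorem}

For a quasi-transitive graph, transience is equivalent to $R_\infty<\infty$. On
such a graph the walk thus has a transient phase exactly when the graph is
transient.

\begin{remark}
Assumption (A2) cannot be omitted from (i). The walk in a Dirichlet environment
on $\Z^2$ is a $\star$-ERRW on two copies of the lattice exchanged by the
involution \cite{BST}. Its translation invariant weights are divergence-free, and
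it is transient when they have a drift \cite{Tou}. We do not address positive
recurrence for $d=2$, or the regime of small weights for $d\ge3$.
\end{remark}

\subsubsection{Mermin--Wagner theorem}

The next theorem says that the environments belonging to two starting points are
nearly singular when the resistance separating these points is large. Set
$r=20\ell$.

\begin{theorem}\label{thm:MW}
Let $U\ni o$ be finite, and suppose that $\Lambda$ contains every vertex within
distance $r$ of $U$. Let $v$ be $\delta$ or an interior vertex outside $U$. Then
\begin{equation}\label{e:MW}
\int\sqrt{d\mu_o\,d\mu_v}\le Ce^{-cR(o,U)} .
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:decay}
{\rm(i)} For $w\in\{\alpha,\alpha^o\}$ and every finite $\Lambda=\Lambda^*$
containing $o$,
\begin{equation}\label{e:escape}
\PP_o^w\bigl(X\text{ leaves }\Lambda\text{ before returning to }\{o,o^*\}\bigr)
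\le Ce^{-cR(o,\Lambda)}.
\end{equation}
{\rm(ii)} For $v\ne o$ and $U=\{i:\dist(o,i)<\dist(o,v)\}$,
\[
\int(x_v/x_o)^c\,d\mu_o^\infty\le Ce^{-cR(o,U)}.
\]
\end{corollary}

On two-dimensional lattices these bounds decay as a power of the distance, and on
strips they decay exponentially. The proof uses the elementary lemmas of
Section~\ref{sec:prelim}.

\begin{proof}
(i) By Lemma~\ref{lem:ac} it suffices to take $w=\alpha^o$. Write
$R=R(o,\Lambda)$ and $U=\{i:\dist(i,V\setminus\Lambda)>r\}$. We may assume that
$R>2r$, and then $o\in U$. Let $h$ be the voltage for $\Lambda$, and let
$\tilde h_i$ be the minimum of $h$ over the ball of radius $r$ around $i$. Then
$\tilde h$ vanishes outside $U$, $\tilde h_o\ge R/2$, and
$\sum_e(\nabla_e\tilde h)^2\le CR$. Dirichlet's principle gives $R(o,U)\ge cR$.

The event in \eqref{e:escape} is a disjoint union over paths $\sigma$ from $o$ to
$\delta$ that avoid $\{o,o^*\}$ after time zero. Put
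$w'=\alpha^o+\one_\sigma+\one_{\sigma^*}$. By \eqref{e:yaglom},
$p(\sigma)f_o^{\alpha^o}=f^{w'}_\delta$. Thus, given that the walk follows
$\sigma$, the environment has law $\mu_\delta^{w'}$. Let
$\rho=d\mu_o/d\mu_\delta$. Since $w'_o=\alpha^o_o+1$ and
$w'_\delta\ge\alpha_\delta$, Lemma~\ref{lem:moments} and \eqref{e:Zratio} give
\[
\int\rho\,d\mu_\delta^{w'}
=\frac{Z_\delta}{Z_o}\,\frac{Z(o,w'+\theta^o)}{Z(\delta,w')}
\le C\alpha_\delta^{1/2}\Bigl(\frac{w'_o}{w'_\delta}\Bigr)^{1/2}\le C .
\]
By Jensen's inequality, $\int\rho^{-1/2}d\mu_\delta^{w'}\ge c$. Multiply this by
the probability of $\sigma$ and sum over $\sigma$. We find that the probability in
\eqref{e:escape} is at most
$C\,\E_o\rho^{-1/2}=C\int\sqrt{d\mu_o\,d\mu_\delta}$, and Theorem~\ref{thm:MW}
applies.

(ii) For large $\Lambda$ we have $Z_o\asymp Z_v$ by \eqref{e:Zratio}, so
\eqref{e:RN} and \eqref{e:MW} give $\E_o(y_v/y_o)^{1/4}\le Ce^{-cR(o,U)}$. Also
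$x_v/x_o\le p(\gamma_v)^{-1}y_v/y_o$, and $p(\gamma_v)$ has a bounded negative
moment by Lemma~\ref{lem:elliptic}. Apply H\"older's inequality, and then Fatou's
lemma as $\Lambda\uparrow V$.
\end{proof}

\subsubsection{Ward identity}

Let $\avg{\cdot}$ be the probability measure on the whole cone $\cC$ with density
proportional to $f_\delta^\alpha(x)\,x_\delta^{\alpha_\delta/2}e^{-x_\delta/2}$.
Under it, the ray of $x$ has law $\mu_\delta$, and $x_\delta$ is an independent
$\chi^2$ variable with $\alpha_\delta$ degrees of freedom. Let $g$ be the inverse
of the matrix
\[
L_{kl}=x_k\one_{k=l}-x_{kl},\qquad k,l\in\Lambda,
\]
and set $g(k,l)=0$ if $k$ or $l$ is $\delta$. Thus $x_lg(k,l)$ is the expected
number of visits to $l$ before $\delta$ for the chain $p$ started at $k$. In
particular $0\le g(k,l)\le g(l,l)$. By symmetry of $x$ we also have
$g(k,l)=g(l^*,k^*)$.

For an edge $e=(i,j)$ of $G_\Lambda$, define the vector field $\cW_e$ by
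\begin{equation}\label{e:Wfield}
\cW_ex_{kl}=x_{kl}(T_{k^*}+T_l)+x_e\one_{(k,l)\in\{e,e^*\}},\qquad
T_l=x_e\bigl(g(l,i)+g(l,j^*)\bigr).
\end{equation}

\begin{theorem}\label{thm:Ward}
The vector field $\cW_e$ is tangent to $\cC$. Let $F$ be a smooth function on
$\cC$ such that $\cW_eF$ and $(1+x_e)(1+\max g)F$ are integrable. Then
\begin{equation}\label{e:Ward}
\avg{\cW_eF}=\bigl\langle F\,\bigl(x_e-\alpha_e-x_eg(j,i)\bigr)\bigr\rangle .
\end{equation}
\end{theorem}

\subsubsection{Consequences for the walk}

We deduce recurrence here. Transience is derived from Theorem~\ref{thm:Ward} in
Section~\ref{sec:transience}.

\begin{proof}[Proof of Theorem~\ref{thm:main}{\rm(i)}]
Since $G$ is recurrent, $R(o,\Lambda)\to\infty$ as $\Lambda\uparrow V$. Under
$\PP_o^{\alpha^o}$ the walk is a mixture of irreducible chains, so it leaves every
finite set. By \eqref{e:escape} it therefore returns to $\{o,o^*\}$ almost surely.
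By Lemma~\ref{lem:ac}, the same holds for every starting point $o$ and every
finite modification of $\alpha$.

At a return time the current weights are again a finite modification of $\alpha$.
The strong Markov property of the pair (position, weights) now shows that
$\{o,o^*\}$ is visited infinitely often. An irreducible chain that visits a finite
set infinitely often is recurrent. Hence $\PP_o^{\alpha^o}$-almost surely every
vertex is visited infinitely often, and Lemma~\ref{lem:ac} transfers this to
$\PP_o^w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
Let $V$ be the set of allowed paths of $k-1$ steps. Each allowed path of $k$ steps
is an edge from its initial part to its final part, and the involution is
reversal. In- and out-degrees are equal, so constant weights satisfy (A3).

The walk passes from $i$ to $i^*$ by retracing its last $k-1$ steps. In the
non-backtracking case it first goes around a unit square that does not contain
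its last edge. Thus (A2) holds with $\ell=k+3$. The graph $G$ is connected, and
translations act freely on it with finitely many orbits. It is therefore roughly
isometric to $\Z^d$ and has the same type \cite[Section 2.6]{LP}, and
$R_\infty<\infty$ when $d\ge3$. Theorem~\ref{thm:main} applies.
\end{proof}

\section{Reductions and moments of the environment}\label{sec:prelim}

\subsection{Subdivision}\label{sec:subdiv}

Replace each edge $e=(i,j)$ by two paths $i\to(e,\pm)\to j$, give the four new
edges weight $\alpha_e/2$, and set $(e,\pm)^*=(e^*,\mp)$. The new graph has no
loops and no self-dual edges. It satisfies (A1)--(A3) with constants
$2\Delta$, $2\ell+2$, $a/2$, $b/2$.

A passage from $i$ to $j$ through $(e,\pm)$ adds one to the total weight from $i$
to the midpoints of $e$, and one to the total weight from $j^*$ to the midpoints
of $e^*$. At even times the new walk is therefore the original one. Resistances
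between original vertices are unchanged, and $R_\infty$ increases by at most one.
If we add to $\Lambda$ the midpoints of the edges inside it, $R(o,\Lambda)$ changes
by at most a factor of two. So Theorem~\ref{thm:main} and the bound
\eqref{e:escape} for $w=\alpha$ pass from the new graph to the original one.

\subsection{Moments}

\begin{lemma}\label{lem:moments}
Let $(u,w)$ and $(v,w')$ be admissible on $G_\Lambda$, with $w,w'\ge a/2$. Suppose
that $|w'-w|\le K$, and that $w'$ differs from $w$ on $n$ edges, none of them
incident to $\delta$. Then
\[
\int\Bigl(\frac{x_v}{x_u}\Bigr)^{1/2}\prod_ep_e^{(w'_e-w_e)/2}\,d\mu_u^w
=\frac{Z(v,w')}{Z(u,w)}
=A\,\Bigl(\frac{w_v}{w_u}\Bigr)^{1/2}
\prod_e\Bigl(\frac{w_e}{w_{\underline e}}\Bigr)^{(w'_e-w_e)/2},
\]
where $|\log A|\le C(n+1)$ and $C$ depends only on $\Delta,a,K$.
\end{lemma}

\begin{proof}
The first equality is immediate from Theorem~\ref{thm:BST}. For $i\in V_1$,
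admissibility gives
\[
\min\{w_i,w_{i^*}\}=\tfrac12\bigl(w_i+w_{i^*}-\one_{u\in\{i,i^*\}}\bigr)
\asymp w_i\asymp w_{i^*},
\]
and similarly for $(v,w')$. At most $C(n+1)$ factors of \eqref{e:Z} differ between
the two pairs. Apply to each of them the estimate $\Gamma(z+s)\asymp z^s\Gamma(z)$,
which is uniform for bounded $s$ and $z,z+s\ge a/4$. The numerator contributes
$\prod_{\tilde E}w_e^{w_e'-w_e}$. The denominator contributes
$(w_v/w_u)^{1/2}\prod_iw_i^{-(w'_i-w_i)/2}$.
\end{proof}

In particular, for every interior vertex $v$,
\begin{equation}\label{e:Zratio}
Z_v\asymp\alpha_\delta^{-1/2}Z_\delta .
\end{equation}

\begin{lemma}\label{lem:elliptic}
There is $s=s(\Delta,\ell,a)>0$ with the following property. If $F$ is a set of
edges with interior tails, and $u$ is interior or equal to $\delta$, then
$\E_u\prod_{e\in F}p_e^{-s}\le C^{|F|}$.
\end{lemma}

\begin{proof}
The function $\theta=\sum_{e\in F}(\one_{c_e}+\one_{c_e^*})$ is symmetric and
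divergence-free. It is supported on at most $C|F|$ edges inside $\Lambda$, and it
is bounded by some $K=K(\Delta,\ell)$. Take $s=a/(4K)$. Since
$\prod_{e\in F}p_e^{-s}\le\prod_ep_e^{-s\theta_e}$, the claim follows from
Lemma~\ref{lem:moments} with $v=u$, $w=\alpha^u$ and $w'=\alpha^u-2s\theta$.
\end{proof}

\subsection{Infinite volume}\label{sec:infinite}

By Lemma~\ref{lem:elliptic}, the laws of $(p_e)$ under $\mu_o$ are tight in
$(0,1]^E$ as $\Lambda\uparrow V$. Since $x_j/x_i=p_e/p_{e^*}$ for $e=(i,j)$, the
laws of $x/x_o$ are tight in $(0,\infty)^E$. Let $\mu_o^\infty$ be a subsequential
limit. Passing to the limit in Theorem~\ref{thm:BST} shows that
$\PP_o^{\alpha^o}$ gives each finite path $\sigma$ from $o$ the probability
$\int p(\sigma)\,d\mu_o^\infty$.

\begin{lemma}\label{lem:ac}
If the positive symmetric weights $w,w'$ differ on finitely many edges, then
$\PP^w_o$ and $\PP_o^{w'}$ are mutually absolutely continuous. Moreover
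$\PP_o^\alpha(A)\le C\,\PP_o^{\alpha^o}(A)^c$ for every event $A$.
\end{lemma}

\begin{proof}
By \cite[Lemma 1]{BST}, $\PP_o^w=\int P_o^W\,\mathsf G_w(dW)$. Here
$\mathsf G_w$ is the law of independent Gamma variables $W_e=W_{e^*}$ with shapes
$w_e$, and $P_o^W$ does not depend on $w$: it is the law of the jump chain of the
$\star$-VRJP with conductances $W$. The first $n$ steps involve only a finite part
of the graph, so the formula holds on $G$.

The measures $\mathsf G_w$ and $\mathsf G_{w'}$ are equivalent, which proves the
first claim. The density $d\mathsf G_\alpha/d\mathsf G_{\alpha^o}$ is proportional
to $\prod W_e^{-\theta^o_e}$, with one factor for each pair $\{e,e^*\}$. As
$\theta^o\le1$, its norm in $L^{1+a/2}(\mathsf G_{\alpha^o})$ is at most $C$.
H\"older's inequality gives the second claim.
\end{proof}

\subsection{Boundary terms}

Integrations by parts will be justified with the cutoffs
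$\zeta_n(x)=\zeta(n^{-2}\sum_f(\log x_f)^2)$, where $\zeta\in C_c^\infty(\R)$
equals one near zero. They have compact support in $\cC$ and tend to one. For
every vector field $\cV$,
\begin{equation}\label{e:cutoff}
|\cV\zeta_n|\le C_\Lambda\,n^{-1}\max_f|\cV\log x_f| .
\end{equation}

\section{Proof of Theorem~\ref{thm:MW}}

Write $R=R(o,U)$ and let $h$ be the voltage \eqref{e:voltage}. Put
\[
Y=\log\frac{d\mu_o}{d\mu_v},\qquad M(t)=\E_ve^{tY},\qquad
\nu_t=\frac{e^{tY}\mu_v}{M(t)},\qquad t\in[0,1].
\]
The left-hand side of \eqref{e:MW} is $M(1/2)$. We have $M(0)=M(1)=1$ and
$(\log M)''(t)=\Var_{\nu_t}Y$, so the task is to bound this variance from below.

\subsection{A local deformation of divergence-free flows}

Let $\varphi\colon V\to\R$ vanish outside $U$, and set $\varphi_\delta=0$. For
$e=(i,j)$ put $\varphi_e=\frac12(\varphi_i+\varphi_{j^*})$. Then
$(\varphi_ex_e)_e$ is symmetric. Because $\dv x=0$, its divergence at $i$ is
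\[
q_i=\sum_{e\text{ out of }i}(\varphi_e-\varphi_i)x_e
-\sum_{e\text{ into }i}(\varphi_e-\varphi_i)x_e ,
\]
and $q_{i^*}=-q_i$ by symmetry. Define the vector field $\cV$ by
\begin{equation}\label{e:Vfield}
\cV x_e=\varphi_ex_e+\frac12\sum_iq_i\,\theta^i_e .
\end{equation}
The divergence of the second term at $k$ is $\frac12(q_{k^*}-q_k)=-q_k$, so $\cV$
is tangent to $\cC$. Only vertices $i$ within distance $\ell+1$ of $U$ contribute.
Hence $\cV$ does not move the edges at $\delta$, and it is tangent to the
cross-section. Since $\cV$ is linear in $x$, its divergence with respect to
Lebesgue measure on the cross-section is a constant, which we call $\kappa$.

Let $\|\varphi\|_k=\max\{|\varphi_m-\varphi_k|:\dist(m,k)\le4\ell\}$ and
$\xi_e=\cV\log x_e$. Fix $\eta\in(0,1/2)$. It will be chosen in
Lemma~\ref{lem:perc} as a function of $\Delta,\ell,a,b$.

\begin{lemma}\label{lem:local}
Let $k\in\Lambda$. Suppose that $\|\varphi\|_k=0$, or that $p_f\ge\eta$ for every
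edge $f$ whose tail is within distance $4\ell$ of $k$. If $z=x_k$, or $z=x_e$ with
$\underline e=k$, then
\[
|\cV\log z-\varphi_k|\le C_\eta\|\varphi\|_k,\qquad
|\cV^2\log z|\le C_\eta\|\varphi\|_k^2 .
\]
Consequently $|\cV\log p_e|\le C_\eta\|\varphi\|_k$ and
$|\cV^2\log p_e|\le C_\eta\|\varphi\|_k^2$ when $\underline e=k$.
\end{lemma}

\begin{proof}
Let $f$ be incident to a vertex within distance $\ell$ of $k$. By
\eqref{e:Vfield}, $\xi_f-\varphi_k$ is a linear combination of boundedly many
ratios $x_{f'}/x_f$. The edges $f'$ are incident to vertices within distance
$2\ell$ of $k$. The coefficients do not depend on $x$ and are bounded by
$C\|\varphi\|_k$. If $\|\varphi\|_k=0$, then $\xi_f\equiv\varphi_k$ and the claims
follow.

Otherwise, let $m$ be within distance $2\ell$ of $k$. An edge $f$ out of $m$
satisfies $\eta x_m\le x_f\le x_m$. So does an edge $f$ into $m$, because $f^*$
leaves $m^*$ and $x_{m^*}=x_m$. All the ratios above are therefore at most
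$C_\eta$, and $|\xi_f-\varphi_k|\le C_\eta\|\varphi\|_k$.

If $\underline e=k$, then $\xi_e$ involves only ratios $x_f/x_e$ with $f$ as at the
start of the proof. Since $\cV(x_f/x_e)=(\xi_f-\xi_e)x_f/x_e$, we get
$|\cV\xi_e|\le C_\eta\|\varphi\|_k^2$. Finally, with sums over the edges out of $k$,
\[
\cV\log x_k=\sum_ep_e\xi_e,\qquad
\cV^2\log x_k=\sum_ep_e\cV\xi_e+\sum_ep_e(\xi_e-\cV\log x_k)^2 . \qedhere
\]
\end{proof}

Let $f_t$ be the density of $\nu_t$ on the cross-section.

\begin{lemma}\label{lem:hessian}
If the hypothesis of Lemma~\ref{lem:local} holds at every $k\in\Lambda$, then
\[
-\cV^2\log f_t\le C_\eta\sum_k\|\varphi\|_k^2,\qquad
|\cV Y-\tfrac12\varphi_o|\le C_\eta\max_k\|\varphi\|_k .
\]
\end{lemma}

\begin{proof}
Up to an additive constant, $\log f_t$ equals
\[
\sum_e\frac{\alpha_e}2\log p_e-\sum_{e\in\tilde E}\log x_e
-\frac12\sum_{i\in V_0}\log x_i+\frac t2\log y_o+\frac{1-t}2\log y_v
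+\frac12\log D .
\]
Terms attached to $\delta$ are annihilated by $\cV$. Lemma~\ref{lem:local} bounds
all the remaining terms except the last. For that one, let $T$ be a random
spanning tree chosen with probability proportional to $\prod_{e\in T}x_e$. Then
\[
\cV^2\log D=\sum_e\mathrm P(e\in T)\,\cV\xi_e+\Var\Bigl(\sum_{e\in T}\xi_e\Bigr)
\ge-\sum_e|\cV\xi_e| .
\]
The second bound follows from \eqref{e:RN}, Lemma~\ref{lem:local} and
$\varphi_v=0$.
\end{proof}

\subsection{An auxiliary percolation}

Let $N$ be the set of vertices within distance $8\ell$ of $U$. All of them are
interior. For $k\in N$ put $\pi_k=\prod_{\underline e=k}p_e$. Fix a smooth function
$\vartheta\colon[0,1]\to[0,\pi/2]$ that equals $\pi/2$ on $[0,\eta]$ and $0$ on
$[2\eta,1]$. Given $x$, declare each $k\in N$ \emph{bad} with probability
$\sin^2\vartheta(\pi_k)$, independently. The set of bad vertices equals $B$ with
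conditional probability $\chi_B^2$, where
\[
\chi_B=\prod_{k\in B}\sin\vartheta(\pi_k)\prod_{k\in N\setminus B}\cos\vartheta(\pi_k).
\]
From now on $\E_o$, $\E_v$ and $\E_{\nu_t}$ include the average over $B$.

Let $\bar B$ be the set of vertices within distance $8\ell$ of $B$, and call its
connected components \emph{clusters}. For a finite set $K$ write
$\osc K=\max_Kh-\min_Kh$. Put $\omega_m=\min\{1,\osc K\}$ if $m$ lies in the
cluster $K$, and $\omega_m=0$ if $m\notin\bar B$. Define
\[
\Xi(B)=\sum_m\omega_m^2,\qquad
\lambda_e^B=|\nabla_eh|+\omega_m+\omega_n\quad\text{for }e=(m,n).
\]
Give length zero to the edges with both ends in $\bar B$, and length $\lambda_e^B$
to all other edges. Let $\varphi^B_k$ be the distance from $k$ to $V\setminus U$
for these lengths, with orientations ignored.

Then $\varphi^B$ vanishes outside $U$, it is constant on each cluster, and
$|\nabla_e\varphi^B|\le\lambda_e^B\le3$. Let $S_k(B)$ be the sum of
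$(\lambda^B_e)^2$ over the edges in the ball of radius $4\ell$ around $k$. It is
increasing in $B$, and
\begin{equation}\label{e:energy}
\|\varphi^B\|_k^2\le CS_k(B),\qquad \sum_kS_k(B)\le C(R+\Xi(B)).
\end{equation}

\begin{lemma}\label{lem:perc}
For every $B$ we have $\varphi_o^B\ge R-\Xi(B)-1$. If $\eta$ is small enough,
depending only on $\Delta,\ell,a,b$, then $\E_ue^{\Xi}\le e^{R/4}$ for
$u\in\{o,v\}$.
\end{lemma}

\begin{proof}
Take a shortest path from $o$ to $V\setminus U$ that visits each cluster in a single
stretch. The function $h$ drops by $R$ along it. The drop inside a cluster $K$ is
at most $\osc K$. Since $\osc K\le|K|$, we have
$\osc K\le\omega+|K|\omega^2$, where $\omega=\min\{1,\osc K\}$. The terms
$|K|\omega^2$ add up to at most $\Xi$. The term $\omega$ is included in the length
of an edge by which the path enters or leaves $K$, unless the whole path lies in
$K$. This proves the first claim.

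For $S\subset N$, Markov's inequality and Lemma~\ref{lem:elliptic} bound the
probability that $S\subset B$ by
\[
\mu_u(\pi_k<2\eta\text{ for all }k\in S)\le(C\eta^s)^{|S|}.
\]
Any finite $S\subset V$ contains at least $c|S|$ points at mutual distances greater
than $16\ell$. If $S\subset\bar B$, each of these points has its own bad vertex
within distance $8\ell$. So for any $\varepsilon>0$ we can choose $\eta$ such that
$S\subset\bar B$ has probability at most $\varepsilon^{|S|}$, for all $S$.

For $\omega\le1$ we have $e^{n\omega^2}\le1+e^n\omega^2$. Hence
$e^\Xi\le\prod_K\bigl(1+e^{|K|}(\osc K)^2\bigr)$, the product being over clusters.
Expand the product, and bound the expectation by a sum over families of disjoint
finite connected sets. This gives
\[
\log\E_ue^\Xi\le\sum_{K\text{ connected}}(e\varepsilon)^{|K|}(\osc K)^2
\le\sum_{f\in E}(\nabla_fh)^2
\sum_{\substack{K\ni\underline f\\ K\text{ connected}}}|K|(e\varepsilon)^{|K|}.
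\]
The last step uses $(\osc K)^2\le|K|\sum_{f\subset K}(\nabla_fh)^2$. At most $C^n$
connected sets of size $n$ contain a given vertex, so the inner sum is at most
$1/4$ for small $\varepsilon$. Now use \eqref{e:voltage}.
\end{proof}

We fix such an $\eta$, and absorb it into the constants.

\subsection{Integration by parts}

\begin{lemma}\label{lem:var}
For $0<t<1$,
\[
R-\E_{\nu_t}\Xi-C\le C\,(\Var_{\nu_t}Y)^{1/2}\,(R+\E_{\nu_t}\Xi)^{1/2}.
\]
\end{lemma}

\begin{proof}
Fix $B$, and let $\cV$ be the vector field \eqref{e:Vfield} with
$\varphi=\varphi^B$. Put $\Psi_B=\chi_Bf_t^{1/2}$, so that $\sum_B\Psi_B^2=f_t$.

On the support of $\chi_B$, the hypothesis of Lemma~\ref{lem:local} holds at every
$k$. Indeed, suppose that $\|\varphi^B\|_k\ne0$. Then the ball of radius $4\ell$
around $k$ meets $U$, so it lies in $N$. It contains no vertex of $B$, since
otherwise it would lie inside one cluster. Hence $\pi_m\ge\eta$ for every $m$ in
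this ball, and so $p_f\ge\eta$ for all edges $f$ out of $m$.

In particular, all $\xi_e$ and $\cV\xi_e$ are bounded on the support of $\chi_B$.
So $\cV\Psi_B$ and $\cV^2\Psi_B$ are bounded by $C_\Lambda f_t^{1/2}$. Also
$Y\in L^2(\nu_t)$, because $M$ is finite on $[0,1]$. By \eqref{e:cutoff}, the
following integrations by parts have no boundary terms.

The operator $\cD=\cV+\kappa/2$ is antisymmetric for Lebesgue measure on the
cross-section. With $\bar Y=\E_{\nu_t}Y$, this gives
\begin{align}
\int\Psi_B^2\,\cV Y&=-2\int(Y-\bar Y)\Psi_B\,\cD\Psi_B,\label{e:ibp1}\\
2\int(\cD\Psi_B)^2&=\int\bigl((\cD\Psi_B)^2-\Psi_B\cD^2\Psi_B\bigr)
=\int Q(\Psi_B),\label{e:ibp2}
\end{align}
where $Q(\Psi)=(\cV\Psi)^2-\Psi\cV^2\Psi$. Note that $\kappa$ has cancelled in
\eqref{e:ibp2}.

The expression $Q$ obeys the product rule
$Q(\Psi\Phi)=\Psi^2Q(\Phi)+\Phi^2Q(\Psi)$, and $Q(\Psi)=-\Psi^2\cV^2\log\Psi$ where
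$\Psi>0$. Let $\tau_k$ be the factor of $\chi_B$ indexed by $k$, and let
$\chi_{B,k}$ be the product of the other factors. Then
\[
Q(\Psi_B)=-\tfrac12\Psi_B^2\,\cV^2\log f_t+f_t\sum_{k\in N}\chi_{B,k}^2\,Q(\tau_k),
\]
and every term vanishes outside the support of $\chi_B$. By
Lemma~\ref{lem:hessian} and \eqref{e:energy}, the first term is at most
$C\Psi_B^2(R+\Xi(B))$.

If $k\in B$, then $\|\varphi^B\|_k=0$, so $\cV\pi_k\equiv0$ and $Q(\tau_k)=0$. If
$k\notin B$, then Lemma~\ref{lem:local} and the smoothness of $\vartheta$ give
$|Q(\tau_k)|\le CS_k(B)$ on the support of $\chi_B$. In this case
$\chi_{B,k}^2=\chi_B^2+\chi_{B\cup\{k\}}^2$. Since $S_k$ is increasing,
\[
\sum_{B\not\ni k}\chi_{B,k}^2S_k(B)\le\sum_B\chi_B^2S_k(B).
\]
Summing \eqref{e:ibp2} over $B$, and using \eqref{e:energy} again, we obtain
\begin{equation}\label{e:fisher}
\sum_B\int(\cD\Psi_B)^2\le C(R+\E_{\nu_t}\Xi).
\end{equation}

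Now sum \eqref{e:ibp1} over $B$. We have $\|\varphi^B\|_k\le12\ell$, so by
Lemmas~\ref{lem:hessian} and \ref{lem:perc} the left-hand side is at least
$\frac12(R-\E_{\nu_t}\Xi)-C$. The Cauchy--Schwarz inequality and \eqref{e:fisher}
bound the right-hand side as claimed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:MW}]
Since $M(1/2)\le1$, we may assume that $R$ exceeds a large constant. If
$M(t)<e^{-R/4}$ for some $t$, then convexity of $\log M$ and $M(0)=M(1)=1$ give
$M(1/2)\le e^{-R/8}$.

Suppose instead that $M(t)\ge e^{-R/4}$ for all $t$. By H\"older's inequality and
Lemma~\ref{lem:perc},
\[
M(t)\,\E_{\nu_t}e^\Xi=\E_ve^{tY+\Xi}\le(\E_oe^\Xi)^t(\E_ve^\Xi)^{1-t}\le e^{R/4}.
\]
Jensen's inequality then gives $\E_{\nu_t}\Xi\le R/2$. By Lemma~\ref{lem:var},
$(\log M)''\ge cR$ on $(0,1)$, and therefore $\log M(1/2)\le-cR/8$.
\end{proof}

\section{Proof of Theorem~\ref{thm:Ward} and transience}

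\subsection{The Ward identity}

Introduce auxiliary variables $t\in\R^\Lambda$, with $t_\delta=0$, and set
\begin{equation}\label{e:Wbeta}
W_{kl}=x_{kl}e^{-t_{k^*}-t_l},\qquad \beta_k=x_ke^{-t_k-t_{k^*}}\quad(k\in\Lambda).
\end{equation}
Let $H_{kl}=\beta_k\one_{k=l}-W_{kl}$ for $k,l\in\Lambda$. Then
\begin{equation}\label{e:H}
L_{kl}=e^{t_{k^*}}H_{kl}e^{t_l},\qquad
H^{-1}_{kl}=e^{t_k}g(k,l)e^{t_{l^*}},\qquad (He^t)_k=W_{k\delta}.
\end{equation}
In Appendix~\ref{app} we show that \eqref{e:Wbeta} maps $\cC\times\R^\Lambda$
diffeomorphically onto an open set of pairs $(W,\beta)$ with $W_e=W_{e^*}$ and
$\beta_k=\beta_{k^*}$. We also show that it carries $\avg{\cdot}\otimes dt$ to a
constant multiple of
\begin{equation}\label{e:Wmeasure}
\prod_{f\in\tilde E}W_f^{\alpha_f-1}
\prod_{k\in\Lambda}\beta_k^{-(\alpha_k+\one_{k=k^*})/2}\;
\frac{e^{-x_\delta/2}}{\sqrt{\det H}}\;dW\,d\beta .
\end{equation}

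\begin{proof}[Proof of Theorem~\ref{thm:Ward}]
Let $\cW=W_e\,\partial/\partial W_e$, taken at fixed $\beta$. It acts on the two
entries $W_{ij}$ and $W_{j^*i^*}$. Differentiating $(He^t)_k=W_{k\delta}$ and using
\eqref{e:H} gives $\cW t_l=T_l$. Hence $\cW$ acts on functions of $x$ as the vector
field $\cW_e$ of \eqref{e:Wfield}, which is therefore tangent to $\cC$.

Since $\dv x=0$, the $l$-th column of $L$ has sum $x_{\delta l}$. So
$\sum_lx_{\delta l}\,g(l,k)=1$ for $k\in\Lambda$. It follows that
$\cW x_\delta=2x_e$, whether or not $e$ is incident to $\delta$. By \eqref{e:H},
\[
\cW\log\det H=-x_e\bigl(g(j,i)+g(i^*,j^*)\bigr)=-2x_eg(j,i).
\]
The divergence of $\cW$ with respect to \eqref{e:Wmeasure} is thus
$\alpha_e-x_e+x_eg(j,i)$.

Apply the divergence theorem to $F(x)\phi(t)$, where $F$ and $\phi$ are smooth with
compact support and $\int\phi\,dt=1$. The term $F\sum_lT_l\,\partial_l\phi$
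integrates to zero in $t$, because $T$ depends only on $x$. What remains is
\eqref{e:Ward}. For general $F$, apply this to $\zeta_nF$ and use \eqref{e:cutoff}
with $|\cW_e\log x_f|\le1+4x_e\max g$.
\end{proof}

We record two formulas. By \eqref{e:Wfield},
\begin{equation}\label{e:Wxe}
\cW_ex_e=x_e+x_e^2\bigl(2g(j,i)+g(i^*,i)+g(j,j^*)\bigr).
\end{equation}
If $\sigma$ is a closed path in $\Lambda$, then $p(\sigma)$ is the product of
$W_f/\beta_{\underline f}$ along $\sigma$. Hence
\begin{equation}\label{e:Wcycle}
\cW_e\log p(\sigma)=\one_\sigma(e)+\one_\sigma(e^*).
\end{equation}

\subsection{Transience}\label{sec:transience}

We prove Theorem~\ref{thm:main}(ii) under the condition $a\ge13+6\Delta R_\infty$.
Together with Section~\ref{sec:subdiv}, this gives the stated form.

\begin{lemma}\label{lem:bound}
For every $\Lambda$, every edge $f$ of $G_\Lambda$ and every $l\in\Lambda$, we have
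$\avg{1/x_f}\le1$ and $\avg{g(l,l)}\le2\Delta R_\infty$.
\end{lemma}

\begin{proof}
We first compare $g$ with a resistance. This is the standard comparison of a
non-reversible chain with its symmetrisation \cite{GL}. Put $F=g(\cdot,l)$. Since
$LF=\one_l$ and $\dv x=0$,
\[
F_l=\sum_{(k,m)}x_{km}F_k(F_k-F_m)=\frac12\sum_fx_f(\nabla_fF)^2 .
\]
By Thomson's principle there is a unit flow $I$ from $l$ to $\delta$ in $G_\Lambda$,
independent of $x$, with $\sum_fI_f^2\le\Delta R_\infty$. The factor $\Delta$
accounts for the merged edges. As $F_l=|\sum_fI_f\nabla_fF|$, the Cauchy--Schwarz
inequality gives
\begin{equation}\label{e:thomson}
g(l,l)\le2\sum_f\frac{I_f^2}{x_f}.
\end{equation}

Next we check integrability for fixed $\Lambda$. Given $f$, form a closed path
$\sigma$ from a simple path from $\delta$ to the tail of $f$, the edge $f$, and a
simple path back to $\delta$. Since $x_m\ge x_{km}=x_kp_{km}$ for each edge $(k,m)$,
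\[
x_\delta\,p(\sigma)\le x_f\le x_\delta/p(\sigma).
\]
The weights $\alpha-2(\one_\sigma+\one_{\sigma^*})$ are positive because $a>12$.
Theorem~\ref{thm:BST} and $p(\sigma)=p(\sigma^*)$ then show that
$\E_\delta\,p(\sigma)^{-2}<\infty$. Hence $x_f$ and $1/x_f$ are square integrable,
and by \eqref{e:thomson} so is $\max g$.

We may therefore take $F=1/x_e$ in \eqref{e:Ward}. By \eqref{e:Wxe}, this gives
\begin{equation}\label{e:closed}
(\alpha_e-1)\avg{1/x_e}=1+\avg{g(j,i)+g(i^*,i)+g(j,j^*)} .
\end{equation}
Let $m=\max_f\avg{1/x_f}<\infty$. Using $g(k,l)\le g(l,l)$ and \eqref{e:thomson} in
\eqref{e:closed}, we obtain $(a-1)m\le1+6\Delta R_\infty m$. Thus $m\le1$, and the
second bound follows from \eqref{e:thomson}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}{\rm(ii)}]
In this proof $\Lambda$ is large, and constants may depend on anything except
$\Lambda$. The expected number of visits to $o$ before $\delta$, for the chain $p$
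started at $o$, is $x_og(o,o)$. We show that it is tight under $\mu_o$.

Fix an edge $e=(o,j)$ and a number $\eta\in(0,1)$. The closed path $c_e$ contains a
path from $o^*$ to $j$, so $g(o^*,o)\ge p(c_e)\,g(j,o)$. Define $s\in(1/2,1)$ by
$(1-s)(2+\eta/2)=1$. Let $\psi\colon\R\to[0,1]$ be smooth, equal to one on
$[\log\eta,\infty)$ and to zero on $(-\infty,\log(\eta/2)]$. Apply \eqref{e:Ward} to
$F=x_e^{s-1}\psi(\log p(c_e))$; the integrability was checked in the proof of
Lemma~\ref{lem:bound}. By \eqref{e:Wxe} and \eqref{e:Wcycle},
\[
\avg{x_e^s\psi}\le C_\eta\avg{x_e^{s-1}}
+\Bigl\langle x_e^s\psi\,\Bigl(g(j,o)-(1-s)\bigl(2g(j,o)+g(o^*,o)\bigr)\Bigr)\Bigr\rangle .
\]
The last term is non-positive by the choice of $s$, and $\avg{x_e^{s-1}}\le1$ by
Lemma~\ref{lem:bound}. On the event $A_\eta=\{p(c_e)\ge\eta\}$ we have
$x_o\le x_e/\eta$. Therefore
\begin{equation}\label{e:UI}
\avg{x_o^s\one_{A_\eta}}\le C_\eta .
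\end{equation}

The variable $x_\delta$ is independent of the ray, and
$\avg{x_\delta^{1/2}}\asymp\alpha_\delta^{1/2}$. By \eqref{e:RN} and
\eqref{e:Zratio}, every scale-invariant event $A$ satisfies
\[
\mu_o(A)=\frac{\avg{y_o^{1/2}\one_A}}{\avg{y_o^{1/2}}}\le C\avg{x_o^{1/2}\one_A}.
\]
Take $A=A_\eta\cap\{x_og(o,o)>K\}$. On this event one of $x_o$ and $g(o,o)$ exceeds
$K^{1/2}$. By \eqref{e:UI} and Lemma~\ref{lem:bound},
$\avg{\one_A}\le C_\eta K^{-s/2}$. Since $s>1/2$, H\"older's inequality and
\eqref{e:UI} show that $\mu_o(A)\to0$ as $K\to\infty$, uniformly in $\Lambda$. By
Lemma~\ref{lem:elliptic}, $\mu_o(A_\eta^c)\to0$ as $\eta\to0$, also uniformly in
$\Lambda$. This proves tightness.

For a fixed finite set $\Lambda'\ni o$, the expected number of visits to $o$ before
leaving $\Lambda'$ is a continuous function of $p$. It is at most $x_og(o,o)$ when
$\Lambda\supset\Lambda'$. Let $\Lambda\uparrow V$ along the subsequence defining
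$\mu_o^\infty$, and then let $\Lambda'\uparrow V$. We find that the chain $p$ is
transient for $\mu_o^\infty$-almost every environment. It is irreducible, so
$\PP_o^{\alpha^o}$-almost surely every vertex is visited finitely often.
Lemma~\ref{lem:ac} transfers this to $\PP_o^w$.
\end{proof}

\appendix
\section{The change of variables}\label{app}

We derive \eqref{e:Wmeasure}. To begin with, let $x$ be any positive symmetric
function on the edges of $G_\Lambda$, not necessarily divergence-free, and define
$(W,\beta)$ by \eqref{e:Wbeta}. The identities \eqref{e:H} still hold. The
matrix-tree theorem gives
\begin{equation}\label{e:Ddet}
D(x)=\det L=e^{2\sum_kt_k}\det H .
\end{equation}
In particular $H$ is invertible, and the last identity in \eqref{e:H} recovers $t$
from $(W,\beta)$. So the map $(x,t)\mapsto(W,\beta)$ is injective.

The map $(\log x,t)\mapsto(\log W,t)$ has Jacobian one. At fixed $W$ we have
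$\beta_k=\sum_lW_{kl}e^{t_l-t_k}$, and so
\[
\frac{\partial\beta_k}{\partial t_l}=-e^{-t_k}H_{kl}e^{t_l}.
\]
Thus $(x,t)\mapsto(W,\beta)$ is a diffeomorphism onto an open set, and
\[
\prod_{f\in\tilde E}\frac{dx_f}{x_f}\,dt
=\frac1{\det H}\prod_{f\in\tilde E}\frac{dW_f}{W_f}\prod_{k\in\Lambda}d\beta_k .
\]

Now impose the constraint. Since $\dv x(k)=e^{t_k+t_{k^*}}(\beta_k-\beta_{k^*})$,
the cone $\cC$ corresponds to $\{\beta_k=\beta_{k^*}\text{ for all }k\}$. Up to a
constant, Lebesgue measure on $\cC$ is obtained by inserting a Dirac function of
$\dv x(k)$ for each $k\in V_1$. In the new variables this restricts $\beta$ to be
symmetric and produces the factor $\prod_{k\in V_1}e^{-t_k-t_{k^*}}$.

By \eqref{e:density}, the density of $\avg{\cdot}$ with respect to Lebesgue measure
on $\cC$ is proportional to
\[
\frac{e^{-x_\delta/2}}{\prod_{f\in\tilde E}x_f}
\times\Bigl(\prod_{f\in\tilde E}x_f^{\alpha_f}\prod_{k\in\Lambda}x_k^{-\alpha_k/2}\Bigr)
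\times\Bigl(D(x)^{1/2}\prod_{k\in V_0\cap\Lambda}x_k^{-1/2}\Bigr).
\]
In the first bracket the variables $t$ cancel, because $\dv\alpha=0$. It equals
$\prod_fW_f^{\alpha_f}\prod_k\beta_k^{-\alpha_k/2}$. By \eqref{e:Ddet}, the second
bracket equals
\[
(\det H)^{1/2}\prod_{k\in V_0\cap\Lambda}\beta_k^{-1/2}\prod_{k\in V_1}e^{t_k+t_{k^*}}.
\]
Its last factor cancels the one produced by the constraint. Collecting the
remaining factors gives \eqref{e:Wmeasure}.

\end{document}
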